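\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

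\title{Mazur's Main Conjecture at the Prime Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(E/\Q\) be an elliptic curve with good ordinary reduction at \(2\).
We prove that its \(2\)-adic \(L\)-function, normalized by the N\'eron
period, generates the characteristic ideal of its dual Selmer group over
the cyclotomic \(\Z_2\)-extension. The equality is integral, and there is
no hypothesis on \(E[2]\). As an application, we obtain the \(2\)-part of
the Birch and Swinnerton-Dyer formula in rank zero over every layer of the
tower. The proof shows that Kato's divisibility holds without inverting
\(2\), and that its defect is unchanged under suitable congruences modulo
\(2\). This reduces the conjecture to the two-primary Birch and
Swinnerton-Dyer formula in rank zero over \(\Q\), which we take from a
recent preprint of OpenAI.
\end{abstract}

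\maketitle

\section{Introduction}

Let \(E/\Q\) be an elliptic curve of conductor \(N\) with good ordinary
reduction at \(2\). Let \(\Q_\infty=\bigcup_n\Q_n\) be the cyclotomic
\(\Z_2\)-extension, and put \(\Gamma=\Gal(\Q_\infty/\Q)\) and
\(\Lambda=\Z_2[[\Gamma]]\). Write \(X_E\) for the Pontryagin dual of
\(\Sel_{2^\infty}(E/\Q_\infty)\), with the Kummer condition at every
place, real places included. Let \(\omega_E\) be a N\'eron differential,
let \(\Omega_E=\int_{E(\R)}|\omega_E|\), and let \(\alpha\in\Z_2^\times\)
be the unit root of \(X^2-a_2X+2\). The \(2\)-adic \(L\)-function
\(\cL_E\in\Lambda[1/2]\) of Mazur and Swinnerton-Dyer \cite{MSD,MTT}
satisfies
\begin{equation}\label{eq:interpolation}
 \mathbf 1(\cL_E)=(1-\alpha^{-1})^2\frac{L(E,1)}{\Omega_E},
 \qquad
 \chi(\cL_E)=\alpha^{-n}\tau(\chi)\frac{L(E,\bar\chi,1)}{\Omega_E}
\end{equation}
for characters \(\chi\) of \(\Gamma\) of conductor \(2^n>1\), where
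\(\tau(\chi)\) is the Gauss sum. Kato \cite{Kato} proved that \(X_E\) is
\(\Lambda\)-torsion and that a generator \(F_E\) of its characteristic
ideal divides \(2^m\cL_E\) for some \(m\). Mazur's main conjecture
\cite{Mazur,MSD,Greenberg} predicts that \(F_E\) and \(\cL_E\) differ by a
unit of \(\Lambda\).

At odd primes, the conjecture is known in many cases by
\cite{Rubin,Kato,GV,SU,BCS,CGS}. At \(2\), Kato's theorem leaves two
questions. The first is whether the power of \(2\) can be removed. The
second is whether the opposite divisibility holds. Greenberg
\cite{Greenberg} studied examples at \(2\), and Matsuno \cite{Matsuno}
determined how the algebraic \(\lambda\)-invariant varies under quadratic
twists. More recently, Burungale and Tian \cite{BT} developed Kolyvagin's
method at \(2\) and obtained an equality in Kato's form of the conjecture
at the augmentation ideal. We answer both questions for all \(E\).

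\begin{theorem}\label{thm:main}
For every elliptic curve \(E/\Q\) with good ordinary reduction at \(2\),
one has \(\cL_E\in\Lambda\) and
\[
        \operatorname{char}_\Lambda X_E=\cL_E\Lambda .
\]
\end{theorem}

The proof uses one result that has so far appeared only as a preprint,
namely the two-primary Birch and Swinnerton-Dyer formula of \cite{OpenAI}.
We need it only in analytic rank zero, and we state it as
Theorem~\ref{thm:bsd}. The next two theorems do not depend on it.

\begin{theorem}\label{thm:mu}
With \(E\) as above, \(\cL_E\) lies in \(\Lambda\) and is divisible by
\(F_E\) in \(\Lambda\). Moreover, \(\mu(\cL_E)=\mu(X_E)\), and both
invariants vanish if \(E\) is \(X_1(N)\)-optimal.
\end{theorem}

The last assertion contains Greenberg's conjecture
\cite[Conjecture~1.11]{Greenberg} for these curves. When \(E[2]\) is
reducible, that conjecture was proved by Lin and Yin \cite{LY}. We do not
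use their result.

The module \(E[2]\) has two distinguished lines. The line \(W_2(E)\) is
the kernel of reduction at \(2\). The line \(W_\infty(E)\) is the image of
the part of \(T_2E\) on which complex conjugation acts by \(-1\). We call
two curves with good ordinary reduction at \(2\) \emph{congruent} if some
\(G_\Q\)-isomorphism \(E[2]\simeq E'[2]\) respects both lines.

\begin{theorem}\label{thm:congruence}
If \(E\) and \(E'\) are congruent and \(\mu(\cL_E)=0\), then
\(\mu(\cL_{E'})=0\) and
\[
 \lambda(\cL_E)-\lambda(X_E)=\lambda(\cL_{E'})-\lambda(X_{E'}).
\]
\end{theorem}

This is the analogue at \(2\) of a theorem of Greenberg and Vatsal
\cite{GV}, whose strategy we follow. Their comparison of modular symbols
uses multiplicity one, which can fail modulo \(2\). We replace it by a
\(q\)-expansion principle for parametrizations \(X_1(M)\to E\) at higher
levels \(M\).

The main conjecture has the following consequence over the layers of the
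tower.

\begin{theorem}\label{thm:layers}
Let \(E\) be as above, and let \(F=\Q_n\), with discriminant \(d_F\). Then
\(L(E/F,1)\ne0\) if and only if \(\Sel_{2^\infty}(E/F)\) is finite. In
that case
\[
 \ord_2\frac{\sqrt{d_F}\,L(E/F,1)}{\Omega_E^{[F:\Q]}}
 =\ord_2\frac{\#\Sha(E/F)[2^\infty]\prod_{w\nmid\infty}c_w(E/F)}
              {(\#E(F))^2}.
\]
\end{theorem}

Section~\ref{sec:background} fixes notation and states the results we
quote. Section~\ref{sec:analytic} studies parametrizations modulo \(2\)
and the invariants of \(\cL_E\). In Section~\ref{sec:mu} we descend Kato's
classes to the real tower and prove Theorem~\ref{thm:mu}.
Section~\ref{sec:main} compares Selmer groups of congruent curves,
constructs a congruent curve of analytic rank zero, and proves the
remaining theorems.

\section{Notation and background}\label{sec:background}

Elliptic curves are defined over \(\Q\) and have good ordinary reduction
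at \(2\). Fix embeddings of \(\overline\Q\) into \(\C\) and
\(\overline\Q_2\), and let \(c\) be complex conjugation. We identify
\(\Gamma\) with \(\Z_2^\times/\{\pm1\}\) and write \(\gamma_a\) for the
class of \(a\). If \(0\ne\xi\in\Lambda[1/2]\) and \(\chi\) is a character
of \(\Gamma\) of sufficiently large conductor \(2^n\), then
\begin{equation}\label{eq:valuation}
        \ord_2\chi(\xi)=\mu(\xi)+2^{3-n}\lambda(\xi).
\end{equation}
Write \(L(E,s)=\prod_\ell P_\ell(\ell^{-s})^{-1}\). For odd \(\ell\), put
\(\cP_\ell=\cP_\ell(E)=P_\ell(\ell^{-1}\gamma_\ell^{-1})\in\Lambda\).
Since the image of \(\gamma_\ell\) in \(\Lambda/2\) is transcendental over
\(\F_2\), one has \(\mu(\cP_\ell)=0\).

\subsection{Modular symbols}

Let \(f\) be the newform of \(E\), and let \(\mathfrak L_E\) be the period
lattice of \(\omega_E\). Whether or not \(E(\R)\) is connected, one has
\(\re\mathfrak L_E=(\Omega_E/2)\Z\). Thus \(2\Omega_E^{-1}\re\) induces
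the nonzero linear form on \(E[2]=\mathfrak L_E/2\mathfrak L_E\) with
kernel \(W_\infty(E)\). For a weight-two cusp form \(g\) with rational
coefficients, set
\[
 [r]_g=\frac2{\Omega_E}\re\Bigl(2\pi i\int_{i\infty}^rg(z)\,dz\Bigr),
 \qquad [r]=[r]_f .
\]
For an even character \(\chi\) of conductor \(2^n>1\), Birch's formula is
\begin{equation}\label{eq:birch}
 \sum_{a\in(\Z/2^n)^\times/\{\pm1\}}\chi(a)[a/2^n]_g
 =\tau(\chi)\frac{L(g,\bar\chi,1)}{\Omega_E}.
\end{equation}
The rule
\begin{equation}\label{eq:measure}
 \nu(a+2^n\Z_2)=\alpha^{-n}[a/2^n]-\alpha^{-n-1}[a/2^{n-1}]
 \qquad(a\text{ odd},\ n\ge1)
\end{equation}
defines an even bounded measure on \(\Z_2^\times\) of total mass
\((1-\alpha^{-1})^2[0]\), and \(\cL_E=\frac12\int\gamma_a\,d\nu(a)\)
\cite{MTT}. By \cite{Rohrlich}, \(\cL_E\ne0\).

\subsection{Selmer groups and Iwasawa cohomology}

Put \(T=T_2E\), \(A=E[2^\infty]\), \(W=E[2]\), and \(T^-=T^{c=-1}\). Let
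\(\widehat E\) be the formal group at \(2\), and put
\(C=\widehat E[2^\infty]\), \(D=A/C\), \(T^0=T_2\widehat E\), and
\(T^{\mathrm{et}}=T/T^0\). Let \(k_n\) be the completion of \(\Q_n\) at
its prime above \(2\), and let \(k_\infty=\bigcup k_n\).

Let \(S\) be a finite set of places containing \(2\), \(\infty\), and the
bad primes, and let \(S_0\) be its set of odd primes. Put
\(G_S=\Gal(\Q_S/\Q)\) and \(G=\Gal(\Q_S/\Q_\infty)\). For \(v\in S\),
write
\(\cH^i_v(M)=\varinjlim_n\bigoplus_{w\mid v}H^i(\Q_{n,w},M)\).
If \(v\) is finite, then \(\Q_\infty\) has finitely many places above
\(v\), and \(\cH^2_v\) vanishes on discrete \(2\)-primary modules. By
\cite[Propositions~2.1 and~2.4]{Greenberg},
\begin{equation}\label{eq:selmer}
 \Sel_{2^\infty}(E/\Q_\infty)=\ker\Bigl(H^1(G,A)\to
 H^1(k_\infty,D)\oplus\cH^1_\infty(A)\oplus
 \bigoplus_{\ell\in S_0}\cH^1_\ell(A)\Bigr).
\end{equation}
The kernel of \(H^1(\R,W)\to H^1(\R,A)\) is the image of
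\(H^1(\R,T)=T^-/(c-1)T\). It therefore consists of the classes of
cocycles whose value at \(c\) lies in \(W_\infty(E)\). Let
\(\mathcal K\subseteq\cH^1_\infty(W)\) be the corresponding subgroup.

Define
\[
 \bH(T)=\varprojlim_nH^1(\Gal(\Q_S/\Q_n),T),\qquad
 \bH_2(T)=\varprojlim_nH^1(k_n,T^{\mathrm{et}}),
\]
and let \(\loc:\bH(T)\to\bH_2(T)\) be the natural map. The module
\(\bH_2(T)\) is dual to \(H^1(k_\infty,C)\). It has \(\Lambda\)-rank one
by the local Euler characteristic formula, and it has no \(2\)-torsion
because \(\varprojlim H^0(k_n,T^{\mathrm{et}}/2)=0\). Poitou--Tate duality
\cite{NSW} gives an exact sequence
\begin{equation}\label{eq:PT}
 H^1(G,A)\to\bigoplus_{v\in S}\cH^1_v(A)\to\bH(T)^\vee\to
 H^2(G,A)\to\cH^2_\infty(A)\to0 .
\end{equation}
We also use the finiteness of \(E(\Q^{\mathrm{ab}})_{\mathrm{tors}}\)
\cite{Ribet}.

\subsection{Kato's classes and formulas in rank zero}

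We quote only parts of \cite{Kato} that allow \(p=2\). Dual exponentials
are written in the basis given by the N\'eron differential, and
\(\sigma_a\) is the automorphism \(\zeta\mapsto\zeta^a\) of a cyclotomic
field.

\begin{theorem}[Kato]\label{thm:kato}
\leavevmode
\begin{enumerate}
\item The module \(X_E\) is torsion, and \(F_E\) divides \(\cL_E\) in
\(\Lambda[1/2]\).
\item The module
\(\bigl(\varprojlim_nH^1(\Gal(\Q_S/\Q(\mu_{2^n})),T)\bigr)[1/2]\) is free
of rank one over \(\Z_2[[\Z_2^\times]][1/2]\). An element whose dual
exponential vanishes at every layer is zero.
\item There are a curve \(E_\bullet\) isogenous to \(E\) and an odd
integer \(e>1\) with the following property. Let \(m=2^nd\), where
\(n\ge2\) and \(d\) is \(1\) or a prime not dividing \(2eN\). There are
classes \(z_m\in H^1(\Q(\mu_m),T_2E_\bullet)\), unramified outside \(mN\),
such that \(z_{2m}\) corestricts to \(z_m\), the class \(z_{2^n\ell}\)
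corestricts to \(P_\ell(\ell^{-1}\sigma_\ell^{-1})z_{2^n}\), and
\[
 \sum_{a\in(\Z/m)^\times}\chi(a)\sigma_a(\exp^*z_m)
 =(1+\chi(-1))\,(e^2-e\bar\chi(e))^2\,
 \frac{L^{(mN)}(E,\chi,1)}{\Omega_{E_\bullet}}
\]
for every character \(\chi\) modulo \(m\). Here
\(\exp^*z_m\in\Q(\mu_m)\), and \(L^{(mN)}\) omits the Euler factors at the
primes dividing \(mN\).
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem~17.4(1),(2)]{Kato}. The freeness in (2) is
\cite[Theorem~12.4(2)]{Kato}. The rest of (2) follows because, by
\cite[Theorem~12.5(1)]{Kato} and \cite{Rohrlich}, a basis has nonzero dual
exponential at almost all characters.

Since powers of \(2\) matter, we explain the normalization in (3). Choose
\(E_\bullet\) so that Kato's lattice \(V_\Z(f)\otimes\Z_{(2)}\) is
\(H^1(E_\bullet(\C),\Z_{(2)})\). The class
\(\delta=2\Omega_{E_\bullet}^{-1}\re\omega_{E_\bullet}\) lies in this
lattice and is fixed by complex conjugation. It is a
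\(\Z_{(2)}\)-combination of the Manin symbols \(\delta(f,1,\xi)\), with
\(\xi\in\mathrm{SL}_2(\Z)\) \cite[Theorem~13.6]{Kato}. Take \(e=1+6N\),
and let \(z_m\) be the same combination of the integral classes
\({}_{e,e}z^{(2)}_m(f,1,1,\xi,\operatorname{prime}(mN))\) of
\cite[(8.1.3)]{Kato}. The norm relations are
\cite[Proposition~8.12]{Kato}. By \cite[Theorems~6.6 and~9.7]{Kato}, the
sum in (3) equals \((e^2-e\bar\chi(e))^2L^{(mN)}(E,\chi,1)\) times the
ratio \(\delta^\pm/\omega_{E_\bullet}^\pm\), where \(\pm=\chi(-1)\). This
ratio is \(2/\Omega_{E_\bullet}\) for even \(\chi\) and \(0\) for odd
\(\chi\).

\begin{theorem}[{Greenberg \cite[Theorem~4.1]{Greenberg}}]\label{thm:euler}
Let \(F=\Q_n\). If \(\Sel_{2^\infty}(E/F)\) is finite, then
\[
 \sum_{\chi}\ord_2\chi(F_E)=
 \ord_2\frac{(\#E(\F_2))^2\,\#\Sha(E/F)[2^\infty]
 \prod_{w\nmid\infty}c_w(E/F)}{(\#E(F))^2},
\]
where \(\chi\) runs over the characters of \(\Gal(F/\Q)\).
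\end{theorem}

Here \(\prod_\chi\chi(F_E)\) is the constant term of a characteristic
series of \(X_E\) over \(\Z_2[[\Gal(\Q_\infty/F)]]\). Note that
\(\ord_2\#E(\F_2)=\ord_2(1-\alpha^{-1})\).

\begin{theorem}[{\cite[Theorem~1.1]{OpenAI}}]\label{thm:bsd}
If \(L(E,1)\ne0\), so that \(E(\Q)\) and \(\Sha(E/\Q)\) are finite by
Kolyvagin's theorem, then
\[
 \ord_2\frac{L(E,1)}{\Omega_E}
 =\ord_2\frac{\#\Sha(E/\Q)\prod_\ell c_\ell(E)}{(\#E(\Q))^2}.
\]
\end{theorem}

\section{Modular parametrizations modulo two}\label{sec:analytic}

Let \(M\ge5\) be odd, let \(X=X_1(M)\), and let \(J\) be its Jacobian. We
use the smooth \(\Z\)-model \(\mathcal X=\mathcal X_\mu(M)\), in which the
cusp \(\infty\) is a section with formal neighborhood
\(\operatorname{Spf}\Z[[q]]\). Over \(\Z_2\), this model is proper with
geometrically connected fibers. A \emph{parametrization} is a morphism
\(\varphi:X\to E\) over \(\Q\) with \(\varphi(\infty)=0\). The N\'eron
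mapping property shows that \(\varphi^*\omega_E\) has integral
\(q\)-expansion. See \cite[proof of Lemma~5.8]{JK}.

\subsection{Double covers}

We first exclude certain subgroups of multiplicative type in \(J\). Vatsal
\cite{Vatsal} studied related subgroups of odd order. Our tool is the
unbounded denominators theorem \cite[Theorem~1.0.1]{CDT}, which says that
a function on the upper half-plane with expansion in \(\Z((q))\) is
modular for a congruence subgroup if it is holomorphic, invariant under a
subgroup of finite index in \(\mathrm{SL}_2(\Z)\), and meromorphic at the
cusps. Compare \cite{CLN} for its connection with Manin constants.

\begin{lemma}\label{lem:multiplicative}
Let \(B\subseteq J[2]\) be a \(G_\Q\)-stable subgroup that reduces to zero
at \(2\). If inertia at \(2\) acts on \(B\) through a \(2\)-group, then
\(B=0\).
\end{lemma}

\begin{proof}
Let \(\mathcal J\) be the abelian scheme extending \(J\) over \(\Z_2\).
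The closure of \(B\) in \(\mathcal J\) is connected. Over the strict
henselization of \(\Z_2\), an inertia-stable flag of \(B\) gives a
filtration of this closure with connected quotients of order \(2\). These
quotients are \(\mu_2\) by \cite{TO}. Hence the closure is of
multiplicative type.

Let \(P\in B\). Over a number field \(K\), represent \(P\) by a divisor
\(\mathfrak d\) that is effective away from \(\infty\). Choose
\(g\in K(X)\) with divisor \(2\mathfrak d\) and with leading
\(q\)-coefficient \(1\). Then \(h=\sqrt g\in K((q))\) defines the \'etale
double cover of \(X\) attached to \(P\) and split at \(\infty\). We claim
that \(g\) is a square in \(\operatorname{Frac}\cO_w[[q]]\) for every
finite place \(w\) of \(K\).

Suppose that \(w\nmid2\). The ring \(\cO_w[[q]]\) is factorial, and \(g\)
has even divisor on its generic fiber. Up to a square, \(g\) is therefore
a constant times an element of \(1+q\cO_w[[q]]\). The second factor is a
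square, and comparison of leading coefficients shows that the constant is
also a square.

Suppose that \(w\mid2\). Since \(B\) is \(G_\Q\)-stable, \(P\) generates a
copy of \(\mu_2\) in \(\mathcal J_{\cO_w}\). The dual of
\(\mathcal J\to\mathcal J/\mu_2\) is \'etale. Its pullback by the
Abel--Jacobi map based at \(\infty\) extends our cover to an \'etale cover
of \(\mathcal X_{\cO_w}\) split along \(\infty\). This cover splits over
\(\cO_w[[q]]\), which proves the claim.

The function \(g\) has poles only at a cusp, so \(mh\) is integral over
\(\Z[j]\subset\Z((q))\) for some integer \(m>0\). By the claim and the
normality of \(\cO_w[[q]][q^{-1}]\), the coefficients of \(mh\) lie in
\(\cO_K\). Each Galois conjugate of \(h\) arises in the same way from a
conjugate of \(P\), and so is modular for a subgroup of finite index.
Apply the unbounded denominators theorem to the coefficientwise traces of
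\(amh\), for \(a\in\cO_K\). Since \(h\) is a linear combination of these
traces, it is invariant under some \(\Gamma(M')\).

The group \(\Gamma_1(M)\) acts on \(h\) by a quadratic character. This
character kills \(\Gamma(MM')\). It also kills all unipotent elements,
because \(g\) has even order at the cusps. By Wohlfahrt's theorem
\cite{Wohlfahrt} it kills \(\Gamma(M)\), and hence all of
\(\Gamma_1(M)\). Thus \(g\) is a square on \(X\), and \(P=0\).
\end{proof}

It follows that a parametrization is determined on homology modulo \(2\)
by its \(q\)-expansion modulo \(2\).

\begin{proposition}\label{prop:q-principle}
Let \(\varphi:X\to E\) and \(\varphi':X\to E'\) be parametrizations whose
differentials \(\varphi^*\omega_E\) and \(\varphi'^*\omega_{E'}\) have
congruent \(q\)-expansions modulo \(2\). Let \(\theta:E[2]\to E'[2]\) be a
\(G_\Q\)-isomorphism carrying \(W_2(E)\) to \(W_2(E')\). Then
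\(\theta\circ\varphi_*=\varphi'_*\) on \(J[2]=H_1(X(\C),\Z/2)\).
\end{proposition}

\begin{proof}
For a smooth proper curve \(Z\) over \(\overline\F_2\), the map
\(\operatorname{dlog}:\operatorname{Pic}(Z)[2]\to H^0(Z,\Omega^1)\) is
injective and commutes with pullback \cite{Serre}. The reduction of \(E\)
has a unique point of order \(2\). This point is rational over \(\F_2\),
so its image is the reduction of \(\omega_E\). The same holds for \(E'\).

Let \(P\in E[2]\). If \(P\notin W_2(E)\), then the reductions of
\(\varphi^*P\) and \(\varphi'^*\theta P\) map to \(\varphi^*\omega_E\) and
\(\varphi'^*\omega_{E'}\) modulo \(2\). These differentials are equal, so
the reductions are equal. If \(P\in W_2(E)\), both reductions vanish.
Lemma~\ref{lem:multiplicative} now applies to the image of
\(\varphi^*-\varphi'^*\theta\), which is a quotient of \(E[2]\). Hence
\(\varphi^*=\varphi'^*\theta\) on \(E[2]\). The map \(\theta\)
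automatically preserves the Weil pairings, and the assertion follows by
duality.
\end{proof}

\begin{corollary}\label{cor:depleted}
Let \(f^S\) be obtained from \(f\) by deleting the coefficients whose index
is divisible by a prime of \(S_0\). If \(N\prod_{\ell\in S_0}\ell^2\)
divides \(M\), then some parametrization \(X_1(M)\to E\) pulls
\(\omega_E\) back to an odd multiple of \(f^Sdq/q\).
\end{corollary}

\begin{proof}
Choose a parametrization \(\pi:X_1(N)\to E\) that is not twice another
one, and write \(\pi^*\omega_E=bf\,dq/q\) with \(b\in\Z\). If \(b\) were
even, Proposition~\ref{prop:q-principle} with \(\varphi'=0\) would show
that \(\pi_*\) kills \(J_1(N)[2]\), a contradiction. Thus \(b\) is odd.

Put \(R=\prod_{\ell\in S_0}\ell^2\), and write
\(f^S=\sum_{r\mid R}b_rf(q^r)\) with \(b_r\in\Z\). The degeneracy map
\(\iota_r\) pulls \(f\,dq/q\) back to \(rf(q^r)dq/q\), as in
\cite[Lemma~2.7]{JK}. The combination
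\(\sum_rb_r(R/r)\,\pi\circ\iota_r\) therefore has differential
\(bRf^Sdq/q\).
\end{proof}

\subsection{The analytic invariants}

We apply these results to the measure \eqref{eq:measure}.

\begin{proposition}\label{prop:analytic-congruence}
Let \(E\) and \(E'\) be congruent, and let \(S\) contain the bad primes of
both. If \(\mu(\cL_E)=0\), then \(\mu(\cL_{E'})=0\) and
\[
 \lambda(\cL_E)+\sum_{\ell\in S_0}\lambda(\cP_\ell(E))
 =\lambda(\cL_{E'})+\sum_{\ell\in S_0}\lambda(\cP_\ell(E')).
\]
\end{proposition}

\begin{proof}
Let \(f'\) be the newform of \(E'\). The forms \(f^S\) and \(f'^S\) are
congruent modulo \(2\), since \(E[2]\simeq E'[2]\) and both eigenvalues at
\(2\) are odd. Apply Proposition~\ref{prop:q-principle} to the
parametrizations of Corollary~\ref{cor:depleted} at a common odd level
\(M\). For odd \(a\), the cusps \(a/2^n\) and \(1/2^n\) are
\(\Gamma_1(M)\)-equivalent. Hence
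\[
        [a/2^n]_{f^S}-[1/2^n]_{f^S}\in\Z_{(2)} .
\]
Because \(\theta\) respects \(W_\infty\), this number is congruent modulo
\(2\) to its analogue for \(E'\).

Put \(\cL_E^S=\cL_E\prod_{\ell\in S_0}\cP_\ell(E)\). Subtracting a constant
from the symbols does not change the sum in \eqref{eq:birch}. Thus
\[
 \alpha^n\chi(\cL_E^S)\equiv\alpha'^n\chi(\cL_{E'}^S)\pmod{2\Z_2[\chi]}
\]
for all \(\chi\) of conductor \(2^n>1\), where \(\alpha'\) is the unit
root for \(E'\). For large \(n\), the left side has valuation less than
\(1\). The two sides then have the same valuation, and
\eqref{eq:valuation} gives the result.
\end{proof}

The next proposition supplies a curve to which this applies. The idea of
deducing analytic \(\mu\)-vanishing from the generation of homology by
symbols with \(p\)-power denominator is due to Kim and Sun \cite{KS}.

\begin{proposition}\label{prop:analytic-mu}
If \(E\) is \(X_1(N)\)-optimal, then \(\mu(\cL_E)\le0\).
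\end{proposition}

\begin{proof}
Suppose that \(\cL_E\in2\Lambda\). Then \(\nu\) takes values in
\(2\Z_2\). We compute in \(\Q_2/2\Z_2\). By \eqref{eq:measure}, one has
\([a/2^n]\equiv\alpha^{-n}[0]\) for every reduced fraction \(a/2^n\) with
\(n\ge0\). The total mass gives \((1-\alpha^{-1})^2[0]\equiv0\). Setting
\(t=(\alpha^{-1}-1)[0]\), we obtain
\begin{equation}\label{eq:affine}
        [a/2^n]\equiv[0]+nt .
\end{equation}

Let \(\mathcal G\) be the group of matrices in \(\mathrm{SL}_2(\Z[1/2])\)
that are upper unipotent modulo \(N\). By Vaserstein's theorem
\cite{Vaserstein,Liehl}, it is generated by its upper and lower unipotent
subgroups. Let \(g\in\mathcal G\) have columns \(v_1,v_2\), and let
\(n_i\in\Z\) be such that \(2^{n_i}v_i\) is primitive in \(\Z^2\). Choose
\(g_0\in\Gamma_0(N)\) with first column \(2^{n_1}v_1\). Then
\(g_0^{-1}2^{n_2}v_2\) is a primitive vector with second entry
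\(2^{n_1+n_2}\). By \eqref{eq:affine},
\[
        [g\infty]+n_1t\equiv[g0]-n_2t-[0].
\]
The left side depends only on \(v_1\), and the right side only on \(v_2\).
Their common value is therefore invariant under right multiplication by
both unipotent subgroups. It is constant on \(\mathcal G\), and it is zero
at \(g=1\).

In particular, \([g\infty]\in2\Z_2\) for all \(g\in\Gamma_1(N)\). By
optimality, these numbers form the group \(b^{-1}\Z\), where the integer
\(b\) is the Manin constant. This is a contradiction.
\end{proof}

\section{The \texorpdfstring{\(\mu\)}{mu}-invariant and the integral
divisibility}\label{sec:mu}

Let \(\cO=\Lambda_{(2)}\). It is a discrete valuation ring with
uniformizer \(2\), and its residue field \(\K\) is the fraction field of
\(\overline\Lambda=\Lambda/2\). In this section \(S\) consists of \(2\),
\(\infty\), and the primes dividing \(N\).

\subsection{Descent to the real tower}

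Corestricting Kato's classes to \(\Q_\infty\) would lose a factor of
\(2\). We descend them instead. Put
\(\rho=(e^2-e\gamma_e)^2\prod_{\ell\mid N}\cP_\ell\), so that
\(\mu(\rho)=0\).

\begin{lemma}\label{lem:descent}
The module \(\bH(T)\) is torsion-free of rank one. For
\(T=T_2E_\bullet\), it contains an element \(y=(y_n)\) with the following
properties.
\begin{enumerate}
\item For every nontrivial character \(\chi\) of \(\Gal(\Q_n/\Q)\),
\[
 \sum_{\sigma\in\Gal(\Q_n/\Q)}\chi(\sigma)\sigma(\exp^*y_n)
 =\bar\chi(\rho)\frac{L(E,\chi,1)}{\Omega_{E_\bullet}}.
\]
\item For every prime \(\ell\equiv1\pmod8\) not dividing \(eN\), the
element \(\cP_\ell y\) is a corestriction from
\(\varprojlim_nH^1(\Gal(\Q_{S\cup\{\ell\}}/\Q_n(\sqrt\ell)),T)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(d\) be \(1\) or a prime as in (2), and put
\(K_n=\Q(\mu_{2^{n+2}},\sqrt d)\). Since \(T^{G_{K_n}}=0\), restriction
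identifies \(H^1(\Q_n(\sqrt d),T)\) with \(H^1(K_n,T)^{c=1}\), compatibly
with corestrictions. The torsion subgroup of \(H^1(K_n,T)\) is
\(E(K_n)[2^\infty]\). These groups stabilize, so the Iwasawa cohomology of
the tower \((K_n)\) has no \(2\)-torsion. The first assertion now follows
from Theorem~\ref{thm:kato}(2).

Let \(\mathbf z_d\) be the system obtained by corestricting the classes
\(z_{2^{n+2}d}\) to \(K_n\). By Theorem~\ref{thm:kato}(3), all dual
exponentials of \((1-c)\mathbf z_d\) vanish. Apply
Theorem~\ref{thm:kato}(2) to \(E\) and, if \(d>1\), to its twist by \(d\).
It gives \((1-c)\mathbf z_d=0\). Thus \(\mathbf z_d\) descends to the tower
\((\Q_n(\sqrt d))\). Let \(y\) be the descent of \(\mathbf z_1\). The sum
in (1) is half the sum in Theorem~\ref{thm:kato}(3), and (2) is the norm
relation.
\end{proof}

\subsection{The local index}

We bound the divisibility of \(\loc y\) by pairing it with local points.
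These are constructed from Honda's theory, as in \cite{Kobayashi}.

\begin{lemma}\label{lem:local}
Let \(E=E_\bullet\). The element \(\loc y\) is not torsion. If it is
divisible by \(2^k\) in \(\bH_2(T)\otimes\cO\), then \(k\le\mu(\cL_E)\).
\end{lemma}

\begin{proof}
Put \(R(X)=(1+X)^{25}-6(1+X)^5+5(1+X)\), so that \(R(0)=R'(0)=0\), and set
\[
        h(X)=\sum_{j\ge0}(\alpha/2)^jR\bigl((1+X)^{2^j}-1\bigr).
\]
The termwise derivative converges in \(\Z_2[[X]]\). Hence \(h\) is defined,
\(h'\in\Z_2[[X]]\), and \(h(X^2+2X)-h(X^2)\in2\Z_2[[X]]\). It follows that
\[
        h(X)-\frac\alpha2h(X^2)\in\Z_2[[X]].
\]
The series \(\log_{\widehat E}\) satisfies the same condition. Indeed, it
has Honda type \(2-a_2\phi+\phi^2=(1-\alpha^{-1}\phi)(2-\alpha\phi)\),
where \(\phi\) substitutes \(X^2\) for \(X\) \cite{Honda}. The functional
equation lemma \cite[\S2.2]{Hazewinkel} gives
\(\exp_{\widehat E}\circ h\in X\Z_2[[X]]\).

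Let \(\chi\) be a character of \(\Gamma\) of conductor \(2^{n+2}\), with
\(n\ge1\). Let \(Q\in\widehat E(k_n)\) be the trace of the point
\((\exp_{\widehat E}\circ h)(\zeta_{2^{n+2}}-1)\). With \(\sigma\) running
over \(\Gal(k_n/\Q_2)\), only the term \(j=0\) contributes to
\[
 \sum_\sigma\bar\chi(\sigma)\sigma(\log_{\widehat E}Q)
 =\tau(\bar\chi)\chi(r),\qquad r=(\gamma_5-1)(\gamma_5-5).
\]
The Kummer class of \(Q\) lies in \(H^1(k_n,T^0)\). The Tate pairing
therefore defines a map
\[
 l_\chi:\bH_2(T)\to\Z_2[\chi],\qquad
 l_\chi(x)=\sum_\sigma\chi(\sigma)\langle\sigma x_n,Q\rangle,
\]
with \(l_\chi(\xi x)=\bar\chi(\xi)l_\chi(x)\) for \(\xi\in\Lambda\). For
classes with coefficients in \(T\), the pairing is
\(\pm\operatorname{Tr}(\exp^*x_n\cdot\log_{\widehat E}Q)\) \cite{BK}.
Lemma~\ref{lem:descent}(1) and \eqref{eq:interpolation} give
\[
        l_\chi(\loc y)=\pm\alpha^{n+2}\chi(r)\bar\chi(\rho\cL_E).
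\]
The valuation of this number tends to \(\mu(\cL_E)\) as \(n\to\infty\).
In particular, \(\loc y\) is not torsion. If \(\xi\loc y=2^kx\) with
\(\mu(\xi)=0\), then applying \(l_\chi\) and letting \(n\to\infty\) gives
\(k\le\mu(\cL_E)\).
\end{proof}

By Lemmas~\ref{lem:descent} and~\ref{lem:local}, the map \(\loc\) is
injective for every curve in the isogeny class. Define
\[
 i(E)=\len_\cO\bigl((\bH_2(T)/\loc\bH(T))\otimes\cO\bigr).
\]

\begin{proposition}\label{prop:index}
One has \(i(E)=\mu(\cL_E)\). This number is zero if \(E\) is
\(X_1(N)\)-optimal.
\end{proposition}

\begin{proof}
We first show that \(i(E)-\mu(\cL_E)\) is an isogeny invariant. An isogeny
of odd degree changes neither term. Let \(\psi:E\to E'\) have degree
\(2\), and regard \(T\) as a sublattice of \(T'=T_2E'\). Put
\[
 a=\len(T'^{\,\mathrm{et}}/T^{\mathrm{et}}),\qquad b=\len(T'^-/T^-).
\]
The index of \(\bH_2(T)\otimes\cO\) in \(\bH_2(T')\otimes\cO\) has length
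\(a\). We claim that the index of \(\bH(T)\otimes\cO\) in
\(\bH(T')\otimes\cO\) has length \(b\).

Suppose that \(b=0\). Then \(H^1(\R,T')\to H^1(\R,T'/T)\) is zero. Hence
\(\bH(T')/\bH(T)\) embeds in the inverse limit of the groups of totally
positive classes in \(\Q_n^\times/\Q_n^{\times2}\) with even valuation
outside \(S\). By Weber's theorem, \(\Q_n\) has odd narrow class number.
Such a class is therefore determined by its valuations at \(S\) modulo
\(2\), and the groups have bounded order. This proves the claim for
\(b=0\). If \(b=1\), apply the same argument to \(2T'\subset T\).
Consequently, \(i(E')-i(E)=a-b\).

Write \(\psi^*\omega_{E'}=u\omega_E\). The formal groups have height one,
so \(\ord_2u=\len(T'^0/T^0)=1-a\). The group \(\re\mathfrak L_E\) has
index \(2^{1-b}\) in \(\re(u^{-1}\mathfrak L_{E'})\). Thus
\[
 \mu(\cL_{E'})-\mu(\cL_E)=\ord_2(\Omega_E/\Omega_{E'})=(1-b)-(1-a)=a-b,
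\]
which proves the invariance.

The invariant is at most zero for \(E_\bullet\) by Lemma~\ref{lem:local}.
For the optimal curve, Proposition~\ref{prop:analytic-mu} then gives
\(0\le i(E)\le\mu(\cL_E)\le0\). Both assertions follow.
\end{proof}

\subsection{The fine Selmer group}

Let \(\Sel_0\subseteq H^1(G,A)\) be the group of classes that vanish at
every place above \(S\). We use the norm relations in the manner of
Kolyvagin, but only for quadratic extensions.

\begin{proposition}\label{prop:fine}
The group \(\Sel_0[2]\) is finite.
\end{proposition}

\begin{proof}
For finite \(v\), the map \(\cH^1_v(W)\to\cH^1_v(A)\) has finite kernel.
It is therefore enough to prove the finiteness of the group
\(Y\subseteq H^1(G,W)\) of classes that vanish at the finite places above
\(S\) and lie in \(\mathcal K\) at infinity.

If \(W\) is reducible, it is an extension of \(\Z/2\) by \(\Z/2\). By
Weber's theorem, \(H^1(G,\Z/2)\) injects into the sum of its localizations
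at the finite places above \(S\). An element of \(Y\) thus comes from a
class in \(H^1(G,\Z/2)\) whose finite localizations lie in a fixed finite
group. Hence \(Y\) is finite.

Assume that \(W\) is irreducible. Then all cyclic isogenies have odd
degree. We may take \(E=E_\bullet\), and \(\mu(\cL_E)=0\) by
Proposition~\ref{prop:index}. Suppose that \(Y\) is infinite.

\emph{Two cocycles.}
By Shapiro's lemma, \(\bH(T)=H^1(G_S,T\otimes\Lambda(\Psi))\), where
\(\Psi:G_S\to\Lambda^\times\) is the inverse of the tautological
character. Put \(V=W\otimes\K(\Psi)\) and \(V^*=W\otimes\K(\Psi^{-1})\).
The Weil pairing gives a perfect invariant pairing \(V\times V^*\to\K\).
It vanishes on \(V_\infty\times V_\infty\), where
\(V_\infty=W_\infty(E)\otimes\K\).

Let \(z\in Z^1(G_S,V)\) be the reduction of a cocycle representing \(y\).
Its class is nonzero, because Lemma~\ref{lem:local} shows that \(y\) is
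not divisible by \(2\) in \(\bH(T)\otimes\cO\). The value at \(c\) of a
cocycle with coefficients in \(T\otimes\Lambda(\Psi)\) lies in
\(T^-\otimes\Lambda\). Hence \(z(c)\in V_\infty\).

Shapiro's lemma also identifies \(H^1(G,W)\) with
\(H^1(G_S,W\otimes(\K/\overline\Lambda)(\Psi^{-1}))\). The cohomology of
\(W\otimes\overline\Lambda(\Psi^{-1})\) is finitely generated over the
discrete valuation ring \(\overline\Lambda\), so this group contains
\(H^1(G_S,W\otimes\overline\Lambda(\Psi^{-1}))\otimes\K/\overline\Lambda\)
with finite index. The same holds locally. Since \(Y\) is infinite, the
localization map defining it also has a nonzero kernel over \(\K\). We
obtain a cocycle \(s\in Z^1(G_S,V^*)\) with nonzero class, which is a
coboundary at each finite place of \(S\) and satisfies
\(s(c)\in V_\infty\).

The cup product \(z\cup s\) is locally trivial at every place of \(S\). The
group \(H^2(G_S,\K)=H^2(G_S,\mu_2)\otimes\K\) injects into the sum of its
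localizations. Hence \(z\cup s=d\varepsilon\) for a continuous cochain
\(\varepsilon:G_S\to\K\).

\emph{A reciprocity law.}
Let \(U=\Gal(\Q_S/\Q(W,\mu_{8N}))\). We claim that
\begin{equation}\label{eq:reciprocity}
 (\Psi(g)-1)\varepsilon(g)=\langle z(g),s(g)\rangle\qquad(g\in U).
\end{equation}
By continuity and Chebotarev's theorem, we may assume that \(g\) is a
Frobenius element at a prime \(\ell\nmid2eN\). Then
\(\ell\equiv1\pmod{8N}\). Let \(\eta:G_{S\cup\{\ell\}}\to\F_2\) be the
additive character of \(\Q(\sqrt\ell)\). It vanishes on the decomposition
groups at \(S\).

By Lemma~\ref{lem:descent}(2), the cocycle \(\cP_\ell y\) is the
augmentation of a cocycle with values in
\(T\otimes\Lambda(\Psi)\otimes\Z_2[\Gal(\Q(\sqrt\ell)/\Q)]\). Let
\(x_0,x_1\) be the two coordinates of its reduction modulo \(2\). Then
\(x_0+x_1=\cP_\ell z\), and the cocycle relation gives
\(dx_1=\eta\cup(x_0+x_1)\). Since \(\cP_\ell\) is invertible in \(\K\),
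the cochain \(\beta=\cP_\ell^{-1}x_1\) satisfies \(d\beta=\eta\cup z\). As
\(\eta(c)=0\), we also have \(\beta(c)\in V_\infty\). It follows that
\[
        \mathfrak m=\beta\cup s+\eta\cup\varepsilon
\]
is a \(2\)-cocycle on \(G_{S\cup\{\ell\}}\) with values in \(\K\). Its
local invariants sum to zero.

At a place of \(S\), the cochain \(\beta\) is a cocycle and
\(\mathfrak m=\beta\cup s\). The invariant vanishes at finite places
because \(s\) is a coboundary there. It vanishes at infinity because
\(\beta(c),s(c)\in V_\infty\).

At \(\ell\), the element \(g\) acts on \(V\) by the scalar
\(\Psi(g)\ne1\), so \(H^1(\Q_\ell,V)=0\). Locally, \(z=da\) with
\(a=z(g)/(\Psi(g)-1)\), and the cocycle \(\beta+\eta\cup a\) is a
coboundary. Thus \(\mathfrak m\) is cohomologous at \(\ell\) to
\(\eta\cup(a\cup s+\varepsilon)\). Here \(\eta\) is ramified, and
\(a\cup s+\varepsilon\) is an unramified homomorphism. The invariant at
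\(\ell\) is therefore \(\langle a,s(g)\rangle+\varepsilon(g)\). Its
vanishing is \eqref{eq:reciprocity}.

\emph{The contradiction.}
Let \(H=\ker(\Psi|_U)\), and choose \(g_0\in U\) with
\(\kappa=\Psi(g_0)\ne1\). The image of \(g_0\) in \(G_S/H\) is central,
and it acts on \(V\) and \(V^*\) by \(\kappa\) and \(\kappa^{-1}\). Hence
\(H^1(G_S/H,V)=H^1(G_S/H,V^*)=0\), and \(z|_H\) and \(s|_H\) are nonzero
equivariant homomorphisms. By \eqref{eq:reciprocity},
\(\langle z(h),s(h)\rangle=0\) on \(H\). Polarizing gives
\[
 \langle z(h_1),s(h_2)\rangle=\langle z(h_2),s(h_1)\rangle
 \qquad(h_1,h_2\in H).
\]
Conjugating \(h_1\) by \(g_0\) multiplies the left side by \(\kappa\) and
the right side by \(\kappa^{-1}\). Since \(\kappa^2\ne1\), both sides
vanish. The image of \(G_\Q\) in \(\mathrm{GL}_2(\F_2)\) contains an
element of order \(3\), and \(\K\) does not contain \(\F_4\). Thus \(V\)
is irreducible, and \(z(H)\) spans it. We conclude that \(s(H)=0\), a
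contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mu}]
The map \(H^1(k_\infty,C)\to H^1(k_\infty,A)\) has finite kernel. By
\eqref{eq:selmer} and \eqref{eq:PT}, the dual of
\(\Sel_{2^\infty}(E/\Q_\infty)/\Sel_0\) is therefore pseudo-isomorphic to
\(\bH_2(T)/\loc\bH(T)\). Propositions~\ref{prop:fine}
and~\ref{prop:index} give
\[
        \mu(X_E)=i(E)=\mu(\cL_E),
\]
with value zero for the optimal curve. By Theorem~\ref{thm:kato}(1), the
quotient \(\cL_E/F_E\) lies in \(\Lambda[1/2]\). Its \(\mu\)-invariant is
zero, so it lies in \(\Lambda\).
\end{proof}

\section{Congruent curves and the main theorems}\label{sec:main}

\subsection{A residual formula for the
\texorpdfstring{\(\lambda\)}{lambda}-invariant}

We now prove the algebraic counterpart of
Proposition~\ref{prop:analytic-congruence}. Compare \cite{GV} for odd
primes and \cite{Matsuno} for the prime \(2\). Working with an Euler
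characteristic avoids any discussion of finite submodules.

\begin{proposition}\label{prop:algebraic-congruence}
Suppose that \(\mu(X_E)=0\). Then
\(\lambda(X_E)+\sum_{\ell\in S_0}\lambda(\cP_\ell(E))\) depends only on
\(S\) and on the triple \((E[2],W_2(E),W_\infty(E))\).
\end{proposition}

\begin{proof}
Consider the localization maps \(u^i:H^i(G,A)\to P^i\) and
\(\bar u^i:H^i(G,W)\to\overline P^i\), where
\begin{align*}
 P^0&=H^0(k_\infty,D),&
 \overline P^0&=H^0(k_\infty,D[2]),\\
 P^1&=H^1(k_\infty,D)\oplus\cH^1_\infty(A),&
 \overline P^1&=H^1(k_\infty,D[2])\oplus\cH^1_\infty(W)/\mathcal K,\\
 P^2&=\cH^2_\infty(A),&
 \overline P^2&=\cH^2_\infty(W).
\end{align*}
Since \(D[2]=W/W_2(E)\), the maps \(\bar u^i\) depend only on \(S\) and
the triple.

The map \(\loc\) is injective, so \(H^1(k_\infty,C)\to\bH(T)^\vee\) is
surjective. Also, \(H^1(k_\infty,A)\to H^1(k_\infty,D)\) is surjective.
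By \eqref{eq:PT}, the map \(u^2\) is bijective and the map in
\eqref{eq:selmer} is surjective. In particular, \(u^1\) is surjective, and
its kernel \(\Sigma\) fits in an exact sequence
\[
 0\to\Sel_{2^\infty}(E/\Q_\infty)\to\Sigma\to
 \bigoplus_{\ell\in S_0}\cH^1_\ell(A)\to0.
\]

For \(w\mid\ell\), the field \(\Q_{\infty,w}\) is the unramified
\(\Z_2\)-extension of \(\Q_\ell\). Thus \(H^1(\Q_{\infty,w},A)\) consists
of the invariants in \(A_{I_\ell}(-1)\) of the prime-to-\(2\) part of the
unramified Galois group. Its corank is the number of reciprocal roots of
\(P_\ell\) that are principal units. There are
\([\Gamma:\overline{\langle\gamma_\ell\rangle}]\) places \(w\), so
\(\cH^1_\ell(A)\) has corank \(\lambda(\cP_\ell)\). Hence \(\Sigma\) is
cofinitely generated over \(\Z_2\), and its corank is the number in the
statement.

For an \(\F_2\)-linear map with finite kernel and cokernel, write
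\(\ind=\dim\ker-\dim\operatorname{coker}\). Let \(u^i[2]\) and \(u^i/2\)
be the maps induced by \(u^i\) on \(2\)-torsion and modulo \(2\). The
snake lemma gives
\[
 \ind u^1[2]-\ind(u^1/2)=\dim\Sigma[2]-\dim\Sigma/2\Sigma
 =\operatorname{corank}\Sigma.
\]
The source and target of \(u^0\) are finite, so
\(\ind u^0[2]=\ind(u^0/2)\). Moreover, \(\ind u^2[2]=0\). For \(i=0,1,2\)
there are compatible exact sequences
\begin{gather*}
 0\to H^{i-1}(G,A)/2\to H^i(G,W)\to H^i(G,A)[2]\to0,\\
 0\to P^{i-1}/2\to\overline P^i\to P^i[2]\to0,
\end{gather*}
with the terms of degree \(-1\) equal to zero. Therefore
\(\ind\bar u^i=\ind(u^{i-1}/2)+\ind u^i[2]\), and
\[
 \operatorname{corank}\Sigma=\ind\bar u^1-\ind\bar u^0-\ind\bar u^2.
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:congruence}]
Let \(S\) contain the bad primes of both curves.
Proposition~\ref{prop:analytic-congruence} gives \(\mu(\cL_{E'})=0\), and
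Theorem~\ref{thm:mu} gives \(\mu(X_E)=\mu(X_{E'})=0\). Subtract the
equality furnished by Proposition~\ref{prop:algebraic-congruence} from
that of Proposition~\ref{prop:analytic-congruence}.
\end{proof}

\subsection{A congruent curve of analytic rank zero}

Positive quadratic twists alone do not suffice here, since they may all
have root number \(-1\). We first move the curve in a family with constant
\(2\)-torsion.

\begin{lemma}\label{lem:rank-zero}
Every \(E\) is congruent to a curve \(E'\) with \(L(E',1)\ne0\).
\end{lemma}

\begin{proof}
Write \(E\) as \(y^2=\prod_{i=1}^3(x-e_i)\), with \(e_1\ne0\). For
\(t\in\Q\) with all \(te_i\ne1\), the curve
\[
        E_t:\quad y^2=\prod_{i=1}^3\Bigl(x-\frac{e_i}{1-te_i}\Bigr)
\]
is defined over \(\Q\), and matching the roots gives a
\(G_\Q\)-isomorphism \(E[2]\simeq E_t[2]\). Suppose that \(t\) is close to
\(0\) in both \(\Q_2\) and \(\R\). The change of variables giving a
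minimal model of \(E\) then gives a model of \(E_t\) over \(\Z_2\) with
the same reduction. By continuity, the isomorphism respects \(W_2\) and
\(W_\infty\). Thus \(E_t\) is congruent to \(E\).

Let \(p\) be an odd prime that splits completely in \(\Q(E[2])\). The
invariant \(j(E_t)\) is that of the four points \(1/t,e_1,e_2,e_3\), so it
has a pole at \(t=1/e_1\in\Q_p\). By weak approximation, we may also
arrange that \(\ord_pj(E_t)<0\).

Twisting by a positive integer \(d\equiv1\pmod8\) does not change a curve
over \(\R\) or \(\Q_2\), and hence preserves congruence. Some such twist
\(E''\) of \(E_t\) has multiplicative reduction at \(p\). Its conductor
\(N''\) is odd and is not a square. We can therefore choose a positive
squarefree \(d\equiv1\pmod8\), prime to \(N''\), for which the root number
\(\chi_d(-N'')w(E'')\) of the twist is \(+1\). By Friedberg and Hoffstein
\cite[Theorem~B]{FH}, some quadratic character with the same local
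components as \(\chi_d\) at \(2\), at \(\infty\), and at the primes
dividing \(N''\) gives a twist \(E'\) of \(E''\) with \(L(E',1)\ne0\).
\end{proof}

\subsection{The main conjecture and its application}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:mu}, we have \(\cL_E=h_EF_E\) with \(h_E\in\Lambda\)
and \(\mu(h_E)=0\). It remains to prove that \(\lambda(h_E)=0\). Since
\(\lambda(\cL_E)\) and \(\lambda(X_E)\) are isogeny invariants, we may
assume that \(E\) is \(X_1(N)\)-optimal. Then \(\mu(\cL_E)=0\).

Choose \(E'\) as in Lemma~\ref{lem:rank-zero}.
Theorem~\ref{thm:congruence} gives \(\lambda(h_E)=\lambda(h_{E'})\). By
\eqref{eq:interpolation} and Theorems~\ref{thm:bsd} and~\ref{thm:euler},
\[
 \ord_2\mathbf 1(\cL_{E'})
 =\ord_2\frac{(\#E'(\F_2))^2\,\#\Sha(E'/\Q)\prod_\ell c_\ell(E')}
              {(\#E'(\Q))^2}
 =\ord_2\mathbf 1(F_{E'}).
\]
Thus \(h_{E'}\in\Lambda\) has unit constant term, and
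\(\lambda(h_{E'})=0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
By Mazur's control theorem \cite[Theorem~1.2]{Greenberg}, the group
\(\Sel_{2^\infty}(E/F)\) is finite if and only if \(\chi(F_E)\ne0\) for
every character \(\chi\) of \(\Gal(F/\Q)\). Theorem~\ref{thm:main}, the
interpolation formula \eqref{eq:interpolation}, and the
conductor-discriminant formula show that \(\prod_\chi\chi(F_E)\) is a
\(2\)-adic unit times
\[
 (1-\alpha^{-1})^2\,\frac{\sqrt{d_F}\,L(E/F,1)}{\Omega_E^{[F:\Q]}}.
\]
This proves the equivalence. The formula follows from
Theorem~\ref{thm:euler}.
\end{proof}

\end{document}
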